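\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thmIntro}{Main Theorem}
\newtheorem*{corIntro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\MM}{\mathcal M}

\title{The Strong Erd\H{o}s--Hajnal Property in Fields and Valued Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03C45, 03C60; Secondary 12J10, 12L12, 11B30}

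\begin{document}

\begin{abstract}
We classify the fields all of whose definable relations have the strong Erd\H{o}s--Hajnal property. An infinite field has this property if and only if it has a distal expansion, if and only if it carries a finitely ramified henselian valuation whose residue field is finite, real closed, or algebraically closed of characteristic zero. In particular, the conclusions of Shelah's conjecture and of the henselianity conjecture follow from a purely combinatorial hypothesis. The main new tool combines a S\'ark\"ozy-type theorem with concentration of measure in spaces of polynomials of large degree.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent
A relation $R\subseteq X\times Y$ has the \emph{strong Erd\H{o}s--Hajnal property} if, for some $\delta>0$, any finite sets $A\subseteq X$ and $B\subseteq Y$ have subsets $A'$, $B'$ of proportion at least~$\delta$ such that $A'\times B'$ is contained in $R$ or disjoint from $R$. We say that a structure has \emph{SEH} if all its definable relations have this property. The real field has SEH by~\cite{APPRS}. Chernikov and Starchenko~\cite{CS} proved that every structure with a distal expansion has SEH, and that no infinite field of positive characteristic does.

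Such combinatorial consequences led Aschenbrenner, Chernikov, Gehret and Ziegler~\cite{ACGZ} to ask which structures have distal expansions. For henselian valued fields they reduced the question to the value group and the residue field, and Okura~\cite{Okura} has since shown that the value group is never an obstruction. For arbitrary fields their classification \cite[Corollary~6.15]{ACGZ} assumes Shelah's conjecture, which says that an infinite NIP field is separably closed, real closed, or has a non-trivial henselian valuation. That conjecture is known for dp-finite fields~\cite{JohnsonVI} and for stable fields of positive characteristic~\cite{CFTY}. However, a stable field of characteristic zero which is not algebraically closed has now been constructed~\cite{newstable}, conditionally on the geometric Lang conjecture, of which a proof has been announced. So NIP cannot be expected to produce a valuation.

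\medskip\noindent
We show that the combinatorial property does produce one. It follows that a field can have SEH only by having a distal expansion. Following~\cite{ACGZ}, call a valuation $v$ \emph{finitely ramified} if for every $n\geq1$ the interval $[0,v(n)]$ of the value group is finite. This is automatic in residue characteristic zero.

\begin{thmIntro}
For an infinite field $K$, in the language of rings, the following are equivalent:
\begin{enumerate}
\item $K$ has SEH;
\item $K$ has a distal expansion;
\item $K$ has a finitely ramified henselian valuation, possibly trivial, whose residue field is finite, real closed, or algebraically closed of characteristic zero.
\end{enumerate}
\end{thmIntro}

\noindent
The implication (2)~$\Rightarrow$~(1) is from~\cite{CS}, and (3)~$\Rightarrow$~(2) follows from~\cite{ACGZ,Okura}. Our contribution is (1)~$\Rightarrow$~(3). It contains \cite[Conjecture~6.17]{ACGZ}, which is the case where $K$ is assumed to have a distal expansion. Under (1) the homogeneous sets need not be definable in any tame structure, so strong honest definitions, smooth measures and the other tools of distality are not available.

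As a consequence, henselianity can be moved from the hypothesis to the conclusion in the theorem of~\cite{ACGZ} on distal expansions of valued fields.

\begin{corIntro}
An infinite valued field has SEH if and only if it has a distal expansion, if and only if it is henselian and finitely ramified and its residue field has SEH.
\end{corIntro}

\noindent
We also find that every infinite stable field with SEH is algebraically closed, so the field of~\cite{newstable} fails SEH. Moreover, every infinite field trace definable in a distal structure satisfies~(3).

\medskip\noindent
Section~\ref{sec:prelim} collects basic facts. In Section~\ref{sec:diff} we show that the difference set of two dense subsets of a box in $\Z^N$ contains a value of every non-degenerate homogeneous polynomial map which reaches a certain open set of adeles. This is the circle method as used by S\'ark\"ozy~\cite{Sarkozy}. We also show, by concentration of measure, that this open set contains a sparse vector.

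Section~\ref{sec:local} contains the key step. In suitable coordinates on a space of polynomials, every sparse vector is a limit of differences of $\ell$th powers. Hence SEH forces certain Kummer curves to have rational points. Duret~\cite{Duret} used such curves to find the independence property in PAC fields. Here they show that, for $\theta$ in the field, the $\ell$th power class of $g(\theta)$ is almost everywhere a locally constant function of the polynomial $g$.

In Section~\ref{sec:scale} we use NIP and Newton polygons to deduce that $1+t$ has the power class of $1$ or of $t$, for almost all $t$ with respect to any dilation-invariant measure. In Section~\ref{sec:val} we turn this into a valuation. That step is an almost-everywhere version of the construction of valuations from rigid elements~\cite{AEJ} and from flag functions~\cite{BT}. Section~\ref{sec:hens} completes the proof, using the definable valuations of Jahnke and Koenigsmann~\cite{JK} and Koenigsmann's descent from Sylow extensions~\cite{Koe03}.

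\subsection*{Conventions and notations}
``Definable'' and ``interpretable'' allow parameters. A structure \emph{has a distal expansion} if its complete theory extends to a distal theory in a larger language. The letter $\ell$ always denotes a prime. For a field $L$ we put $P=P(L):=(L^\times)^\ell$ and let $\chi\colon L^\times\to L^\times/P$ be the quotient map, with the target written additively. We call $\chi(a)$ the \emph{class} of $a$. The absolute Galois group of $L$ is $G_L$, and the residue field of a valuation $v$ on $L$ is $Lv$. The space of polynomials over $k$ of degree at most $d$ is $k[X]_{\leq d}$. A \emph{mean} on a set is a finitely additive probability measure defined on all its subsets.

\section{Preliminaries}\label{sec:prelim}

\subsection{The strong Erd\H{o}s--Hajnal property}
We use the following observations without further mention. A constant $\delta$ that works for a parameter-free formula $\varphi(x;y,z)$ also works for every instance $\varphi(x;y,c)$, so SEH depends only on the complete theory. It passes to interpretable structures, by choosing representatives. In particular it passes to finite field extensions, and to residue fields of definable valuations. It implies NIP, since a formula with the independence property encodes all finite bipartite graphs, including random ones. In an infinite structure we may allow $A$ and $B$ to be finite families with repetitions, by adding dummy variables. Finally, applying SEH repeatedly, we can make $A'\times B'$ homogeneous for finitely many definable relations at once.

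\begin{fact}[\cite{CS}; see also {\cite[Section~7]{Walsberg}}]\label{fac:CS}
Every structure with a distal expansion has SEH. Every infinite field with SEH has characteristic zero.
\end{fact}

\begin{fact}\label{fac:AKE}
\mbox{}
\begin{enumerate}
\item A finitely ramified henselian valued field whose residue field has a distal expansion has a distal expansion \textup{(\cite[Main Theorem]{ACGZ}} together with \textup{\cite{Okura})}.
\item An NIP henselian valued field with finite residue field is finitely ramified \textup{\cite[Fact~2.18]{ACGZ}}.
\end{enumerate}
\end{fact}

\noindent
Finite fields, real closed fields and algebraically closed fields of characteristic zero have distal expansions. So these facts give (3)~$\Rightarrow$~(2)~$\Rightarrow$~(1) in the Main Theorem.

\subsection{The weak topology}
Let $p$ range over the places of $\Q$, with $\Q_\infty=\R$, and let $\A\supseteq\R\times\Zh$ be the ring of adeles. A finite-dimensional $\Q$-vector space $V$ is dense in $\prod_p (V\otimes\Q_p)$, by weak approximation. We always give $V$ the topology induced by the product topology. Thus a basic open set imposes open conditions at finitely many places and none at the others. This topology has a countable base. It applies in particular to $k[X]_{\leq d}$, for a number field $k$.

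\section{Polynomial Values in Difference Sets}\label{sec:diff}

\noindent
\emph{In this section $\delta>0$, and the coordinates of $\Q^N$ are partitioned into $D+1$ blocks. We are given an infinite set $\MM$ of factorials $\geq 4!$, and for each $M\in\MM$ two subsets $A_M$, $B_M$ of $\{1,\dots,M/4\}^N$, each with at least $\delta(M/4)^N$ elements.}

\begin{prop}\label{prop:diff}
After replacing $\MM$ by an infinite subset, there is an open set $\Omega\subseteq\R^N\times\Zh^N$ with the following properties.
\begin{enumerate}
\item Some point of $\Omega$ is zero on all but at most $2\sqrt{D+1}/\delta$ blocks.
\item Let $\varphi\colon\Q^m\to\Q^N$ be a homogeneous polynomial map of degree $\ell$ whose image spans $\Q^N$, and suppose $\varphi(\A^m)$ meets $\Omega$. Let $Y$ be a finite union of proper subspaces of $\Q^m$. Then for all large $M\in\MM$ there is $y\in\Q^m\setminus Y$ with $\varphi(y)\in A_M-B_M$.
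\end{enumerate}
\end{prop}

\noindent
We first define $\Omega$. Let $G:=(\R/\Z)^N\times\Zh^N$ and $\mathcal C:=[0,1/4]^N\times\Zh^N$. We view $\mathcal C$ as a subset of both $G$ and $\R^N\times\Zh^N$. Give each point $(n/M,n)$ with $n\in A_M$ the mass $M^{-N}$. If $A_M$ were the whole box, these measures would converge weakly to Haar measure on $G$ restricted to $\mathcal C$. So after shrinking $\MM$ they converge weakly to $\alpha\,dx$, where $0\leq\alpha\leq 1_{\mathcal C}$ and $\int\alpha\geq\delta4^{-N}$. Define $\beta$ from the $B_M$ in the same way. The sets $A:=\{\alpha>0\}$ and $B:=\{\beta>0\}$ have relative measure at least $\delta$ in $\mathcal C$. Put
\[
\Omega:=\big\{z\in\R^N\times\Zh^N : A\cap(B+z)\text{ has positive measure}\big\}.
\]
This set is open, since a convolution of two $L^2$-functions is continuous. It is contained in $[-1/4,1/4]^N\times\Zh^N$.

\begin{proof}[Proof of \textup{(1)}]
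The averages of $1_A$ and $1_B$ over shrinking neighborhoods converge in $L^1$ to $1_A$ and $1_B$. So there is a sequence of neighborhoods $U_i$ of $0$ such that, for almost all $x\in A$ and $x'\in B$, the densities of $A$ in $x+U_i$ and of $B$ in $x'+U_i$ tend to $1$. For such points $x-x'\in\Omega$. Choose compact sets $A_0\subseteq A$ and $B_0\subseteq B$ of such points, each of relative measure at least $\delta/2$.

The blocks make $\mathcal C$ a product of $D+1$ probability spaces. Let $f(x)$ be the least number of blocks in which $x$ differs from a point of $A_0$. This function is lower semicontinuous, and it changes by at most $1$ when one block is changed. By the Efron--Stein inequality \cite[Section~3.1]{BLM}, its variance is at most $D+1$. Let $R$ be the minimum of $f$ on $B_0$. Since $f$ vanishes on $A_0$, the variance $\frac12\E\big(f(x)-f(x')\big)^2$ is at least $(\delta/2)^2R^2$. Hence $R\leq2\sqrt{D+1}/\delta$.
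\end{proof}

\noindent
For (2) we need Weyl's inequality in the following form. We write $\mathrm e(x):=\exp(2\pi ix)$, and $\|x\|$ for the distance from $x$ to $\Z$.

\begin{fact}[{see \cite[Proposition~4.3]{GT}}]\label{fac:Weyl}
For each $\eta>0$ there is $C=C(\ell,\eta)$ such that the following holds. If $f=\lambda X^\ell+\cdots\in\R[X]_{\leq\ell}$ and $\big|\sum_{s=1}^R\mathrm e(f(s))\big|\geq\eta R$, then $\|q\lambda\|\leq CR^{-\ell}$ for some integer $q$ with $1\leq q\leq C$.
\end{fact}

\begin{proof}[Proof of \textup{(2)}]
Choose $U=U_\infty\times U_f\subseteq\A^m$ with $\varphi(U)\subseteq\Omega$, where $U_\infty$ is a bounded open box and $U_f$ is a coset of a compact open subgroup of the finite adeles. The rational points of $U_f$ form a coset of a lattice $\Lambda\subseteq\Q^m$. Let $\Pi_M$ be the set of points of this coset which lie in $M^{1/\ell}U_\infty$. As $M\to\infty$, the points $(M^{-1/\ell}y,y)$ with $y\in\Pi_M$ equidistribute in $U$, and the proportion of $\Pi_M$ lying in $Y$ tends to $0$. So it suffices to show that
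\[
T_M:=\E_{y\in\Pi_M}\ M^{-N}\big|\{n\in B_M: n+\varphi(y)\in A_M\}\big|
\]
has a positive limit.

For $y\in\Pi_M$ we have $\varphi(y)\in\Z^N\cap[-M/4,M/4]^N$. Thus $T_M$ can be computed in $(\Z/M\Z)^N$. With normalized Fourier coefficients,
\begin{equation}\label{eq:fourier}
T_M=\sum_{\xi\in(\Z/M\Z)^N}\widehat{1_{A_M}}(\xi)\,\overline{\widehat{1_{B_M}}(\xi)}\,\nu_M(\xi),\qquad
\nu_M(\xi):=\E_{y\in\Pi_M}\mathrm e\big(\xi\cdot\varphi(y)/M\big).
\end{equation}
A character $\gamma$ of $G$ is given by a pair $(s,q)\in\Z^N\times(\Q/\Z)^N$. For large $M$ it determines the frequency $\gamma_M:=s+Mq$, and distinct characters give distinct frequencies for large $M$. By weak convergence and equidistribution, the term of~\eqref{eq:fourier} indexed by $\gamma_M$ tends to
\begin{equation}\label{eq:term}
\widehat\alpha(\gamma)\,\overline{\widehat\beta(\gamma)}\ \E_{u\in U}\gamma\big(\varphi(u)\big).
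\end{equation}

Let $\eta>0$. We claim that there is a finite set $\Xi$ of characters such that, for large $M$, every $\xi$ with $|\nu_M(\xi)|\geq\eta$ is $\gamma_M$ for some $\gamma\in\Xi$. Fix $v_1,\dots,v_N\in\Lambda$ such that the $\varphi(v_i)$ form a basis of $\Q^N$, and represent $\xi$ by an element of $\Z^N$. For each $i$, split $\Pi_M$ into maximal progressions with difference $v_i$. For a small constant $c>0$, at most a proportion $\eta/2$ of $\Pi_M$ lies in progressions shorter than $cM^{1/\ell}$, because such points are near the boundary of the box. So on one of the other progressions the average of $\mathrm e(\xi\cdot\varphi(y)/M)$ has modulus at least $\eta/2$. Along it the phase is a polynomial with leading coefficient $\xi\cdot\varphi(v_i)/M$. Fact~\ref{fac:Weyl} gives
\[
\big\|q_1\,\xi\cdot\varphi(v_i)/M\big\|=O(1/M)\qquad(i=1,\dots,N),
\]
where the integer $q_1\geq1$ and the implied constant do not depend on $M$ or $\xi$. The vectors $q_1\varphi(v_i)$ generate a group containing $q_0\Z^N$ for some $q_0\geq1$. Hence $\xi/M$ is within $O(1/M)$ of $q_0^{-1}\Z^N$, which proves the claim.

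By Cauchy--Schwarz and Parseval, the remaining frequencies contribute at most~$\eta$ to~\eqref{eq:fourier}. This stays true when $\Xi$ is enlarged. Therefore $T_M$ tends to the absolutely convergent sum of the terms~\eqref{eq:term}. That sum is
\[
\E_{u\in U}\int_G\alpha\big(x+\varphi(u)\big)\beta(x)\,dx,
\]
which is positive since $\varphi(U)\subseteq\Omega$.
\end{proof}

\section{Local Constancy of Power Classes}\label{sec:local}

\noindent
\emph{In this section $L$ is an infinite field with SEH, $k\subseteq L$ is a number field, and $\theta\in L$.}

\begin{definition}
Let $g\in k[X]$ have degree $d$, with $g(\theta)\neq0$. We call $g$ \textbf{steady} at $\theta$ if $g'(\theta)\in g(\theta)P$ for all $g'$ in some neighborhood of $g$ in $k[X]_{\leq d}$.
\end{definition}

\noindent
(Primes never denote derivatives in this paper.) For example, in $\mathbb C(\!(\theta)\!)$ the unsteady polynomials are the multiples of $X$. The next result is the only one whose proof uses homogeneous sets directly.

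\begin{theorem}\label{thm:steady}
Let $g_1,g_2,\ldots\in k[X]$ be pairwise coprime, of the same degree $d\geq1$, with $g_j(\theta)\neq0$ for all $j$. Then some $g_j$ is steady at $\theta$.
\end{theorem}

\begin{proof}
Suppose no $g_j$ is steady. For $n\geq1$ and $\sigma\subseteq\{1,\dots,n\}$ consider the definable set
\[
W_\sigma:=\Big\{a\in L^n:\ \exists x\ \bigwedge_{i=1}^n\big(x-a_i\in P\Leftrightarrow i\notin\sigma\big)\Big\}.
\]
By NIP we can fix $n$ with $\bigcap_\sigma W_\sigma=\emptyset$. Let $\delta>0$ be a strong Erd\H{o}s--Hajnal constant for the $2^n$ relations $a-b\in W_\sigma$ taken together.

\medskip\noindent
\emph{Step 1: the box.} Choose a multiple $D$ of $\ell$ so large that
\[
2\sqrt{D+1}/\delta\leq D/\ell\quad\text{and}\quad D-D/\ell\geq n.
\]
Put $r:=d(D-D/\ell)$, so $r\geq nd$, and let $E:=k[X]_{\leq\ell r}$. The polynomial $F:=(g_1\cdots g_D)^{\ell-1}$ has degree $\ell r$. Partial fractions give $E=E_0\oplus\dots\oplus E_D$, where
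\[
E_0:=kF,\qquad E_j:=\big(F/g_j^{\ell-1}\big)\cdot k[X]_{\leq(\ell-1)d-1}\quad(1\leq j\leq D).
\]
Identify $E^n$ with $\Q^N$ in such a way that $E_0^n,\dots,E_D^n$ are blocks of coordinates. Evaluation at $\theta$ is a $\Q$-linear map $\Q^N\to L^n$.

For each factorial $M\geq4!$, apply SEH to two copies of the family of evaluations of the points of $\{1,\dots,M/4\}^N$. We obtain subsets $A_M$, $B_M$ of this box, of proportion at least $\delta$, which are homogeneous for all our relations. Since $\bigcap_\sigma W_\sigma=\emptyset$, there is a single $\sigma$ such that for infinitely many $M$,
\begin{equation}\label{eq:avoid}
a(\theta)\notin W_\sigma\quad\text{for all }a\in A_M-B_M.
\end{equation}
Apply Proposition~\ref{prop:diff} to these $M$. We get an open set $\Omega$, a set $J\subseteq\{1,\dots,D\}$ with $|J|=D/\ell$, and a point $z\in\Omega$ which is zero on the blocks $E_j^n$ with $j\notin J\cup\{0\}$. Fix a finite set $S\ni\infty$ of places such that $\Omega$ contains every point of $\R^N\times\Zh^N$ which is close enough to $z$ at the places in $S$.

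\medskip\noindent
\emph{Step 2: approximating $z$ by differences of powers.} Let $u$ be the product of the $g_j$ with $j\in\{1,\dots,D\}\setminus J$, so $\deg u=r$. Let $q_1,\dots,q_n$ be $n$ distinct ones among these $g_j$. For $j\in J\cup\{0\}$ we have $E_j\subseteq u^{\ell-1}k[X]_{\leq r}$. So at a place $p\in S$ the component of $z$ has the form
\[
z_p=\big(\ell u^{\ell-1}h_1,\dots,\ell u^{\ell-1}h_n\big),\qquad h_i\in k[X]_{\leq r}\otimes\Q_p.
\]
As $nd\leq r$, there is $h\in k[X]_{\leq r}\otimes\Q_p$ with $h\equiv h_i \bmod q_i$ for all $i$. For $\tau\in\Q_p^\times$ put
\[
x:=\frac{u+\tau^\ell h}{\tau},\qquad y_i:=\frac{u+\tau^\ell(h-h_i)}{\tau q_i}\ \in\ k[X]_{\leq r-d}\otimes\Q_p.
\]
Then $x^\ell-q_i^\ell y_i^\ell=\ell u^{\ell-1}h_i+O(\tau^\ell)$ as $\tau\to0$. Make this choice with a small $\tau$ at each $p\in S$, and take $x=y_i=0$ at the other places. This gives an adelic point $(x,y_1,\dots,y_n)$ with $(x^\ell-q_i^\ell y_i^\ell)_{i\leq n}\in\Omega$.

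\medskip\noindent
\emph{Step 3: twisting.} For $i\notin\sigma$ let $q_i':=q_i$. For $i\in\sigma$, as $q_i$ is not steady, we can choose $q_i'\in k[X]_{\leq d}$ arbitrarily close to $q_i$ with $q_i'(\theta)\notin q_i(\theta)P$. Put $Q_i:=q_i'q_i^{\ell-1}$ and define
\[
\varphi\colon k[X]_{\leq r}\times\big(k[X]_{\leq r-d}\big)^n\to E^n,\qquad \varphi(x,y_1,\dots,y_n):=\big(x^\ell-Q_iy_i^\ell\big)_{i\leq n}.
\]
If the $q_i'$ are close enough to the $q_i$, then the $Q_i$ are pairwise coprime of degree $\ell d$, and $\varphi$ maps the adelic point of Step~2 into $\Omega$.

The image of $\varphi$ spans $E^n$ over $\Q$. To see this, let $\xi_1,\dots,\xi_n$ be $\Q$-linear forms on $E$ such that $\sum_i\xi_i(x^\ell-Q_iy_i^\ell)$ vanishes identically. By polarization, the $\ell$th powers of elements of $k[X]_{\leq s}$ span $k[X]_{\leq\ell s}$ over $\Q$. So $\sum_i\xi_i=0$, and $\xi_i$ vanishes on the multiples of $Q_i$ in $E$. Given $f\in E$ and $i$, since $n\ell d\leq\ell r$ there is $f'\in E$ congruent to $f$ modulo $Q_i$ and divisible by the other $Q_j$. Then $\xi_i(f)=\sum_j\xi_j(f')=0$.

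Now Proposition~\ref{prop:diff}(2) yields an $M$ satisfying~\eqref{eq:avoid} and polynomials $x,y_1,\dots,y_n$ over $k$, with all $y_i(\theta)\neq0$, such that $a:=\varphi(x,y_1,\dots,y_n)\in A_M-B_M$. We have
\[
x(\theta)^\ell-a_i(\theta)=\frac{q_i'(\theta)}{q_i(\theta)}\,\big(q_i(\theta)y_i(\theta)\big)^\ell,
\]
and this lies in $P$ exactly when $i\notin\sigma$. Thus $a(\theta)\in W_\sigma$, contradicting~\eqref{eq:avoid}.
\end{proof}

\begin{cor}\label{cor:Sigma}
The group $\Q^\times\cap P$ is open and of finite index in $\Q^\times$.
\end{cor}
\begin{proof}
Some $g=X+j$ with $j\geq1$ is steady at $0$. Taking $g'=\gamma g$ shows that all $\gamma\in\Q$ close to $1$ lie in $P$. By weak approximation, $\Q^\times\cap P$ then contains the kernel of $\Q^\times\to\prod_{p\in S}\Q_p^\times/(\Q_p^\times)^\ell$ for some finite $S$.
\end{proof}

\section{Power Classes at a Generic Scale}\label{sec:scale}

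\noindent
\emph{In this section and the next, $L$ is an infinite $\aleph_1$-saturated field with SEH which contains a primitive $\ell^2$th root of unity $\omega$. We put $k:=\Q(\omega)$ and $\zeta:=\omega^\ell$.} Note that $\zeta$ and $-1$ are $\ell$th powers in $k$.

A finitely additive probability measure on the $k$-definable subsets of $L^\times$ is countably additive, by saturation. We extend it to the $\sigma$-algebra these sets generate. Call it an \emph{invariant measure} if it is invariant under multiplication by $H=(\Q^\times)^N$ for some $N\geq1$. Every finite subset of $L^\times$ has infinitely many disjoint dilates. So for an invariant measure, almost every $t$ is transcendental over $k$. Our goal is the following.

\begin{theorem}\label{thm:flag}
For every invariant measure, almost every $t\in L^\times$ satisfies
\begin{enumerate}
\item $\chi(1+t)\in\{0,\chi(t)\}$, and
\item $\chi(1+\gamma t)=\chi(1+t)$ for all $\gamma\in\Q^\times\cap P$.
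\end{enumerate}
\end{theorem}

\subsection{Continuity in measure}
In this subsection and the next we fix an invariant measure $\mu$, a group $H$ as above, and $e\in\{1,\ell\}$. Let $R_t:=L[Y]/(Y^e-t)$, a finite product of finite extensions of $L$, and let $\theta_t$ be the image of $Y$ in $R_t$. For $c\in k(X)^\times$ and transcendental $t$, let $[c]=[c]_t$ be the class of $c(\theta_t)$ in $R_t^\times/(R_t^\times)^\ell$. The condition $[c]_t=0$ is $k$-definable in $t$. For $a\in\Q^\times$ we have
\begin{equation}\label{eq:scale}
[c(aX)]_t=0\quad\Longleftrightarrow\quad[c]_{a^et}=0.
\end{equation}
So substituting $aX$ for $X$, with $a\in H$, does not change probabilities.

\begin{lemma}\label{lem:cont}
Let $g\in k[X]$ with $g(0)\neq0$, and let $\eta>0$. There is a neighborhood $U$ of $g$ in $k[X]_{\leq\deg g}$ such that, with probability $>1-\eta$, we have $[g']=[g]$ for all $g'\in U$.
\end{lemma}
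\begin{proof}
Multiplying by $1+X$ reduces the case of constant $g$ to the case $\deg g\geq1$. Let $B$ be the set of transcendental $t$ for which no neighborhood works. The topology has a countable base, so $B$ is measurable and it suffices to show $\mu(B)=0$.

Otherwise, fix $a\in H$ with $a>1$. By Poincar\'e recurrence there is $t$ with $a^{ei}t\in B$ for infinitely many $i\geq 1$. By~\eqref{eq:scale} there is a component of $\theta_t$, lying in a finite extension of $L$, at which infinitely many of the polynomials $g(a^iX)$ are unsteady. Since $g(0)\neq0$, each of these polynomials is coprime to all but finitely many of the others. So infinitely many of them are pairwise coprime, contradicting Theorem~\ref{thm:steady}.
\end{proof}

\noindent
The next lemma splits a polynomial along its Newton polygon. The factors exist only over the completions of $k$, and only at the places where the parameter is small. An auxiliary factor takes care of the other places.

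\begin{lemma}\label{lem:split}
Let $G\in k[Z,X]$, and suppose
\[
G=\prod_{s=1}^m F_s(Z,Z^sX),\qquad F_s\in k[[Z]][X],\quad F_s(Z,0)=1,
\]
where $h_s:=F_s(0,X)$ has the same degree in $X$ as $F_s$. Then the probability that
\[
[G(a,X)]=\sum_{s=1}^m[h_s(a^sX)]
\]
tends to $1$ as $a\in H$ tends to $0$.
\end{lemma}
\begin{proof}
The coefficients of the $F_s$ are algebraic over $k(Z)$. By Eisenstein's theorem they converge near $0$ at every place of $k$. Let $\eta>0$ and $h:=\prod_sh_s$. Take open neighborhoods $U_s$ of $h_s$ and $U$ of $h$ as in Lemma~\ref{lem:cont}. We may assume they are given by open conditions at the places in a finite set $S$.

Let $a\in H$ be so small at the places in $S$ that the polynomials $F_s(a,X)$ are defined there, have degree $\deg h_s$, and satisfy the conditions defining $U_s$. Then $G_a:=G(a,X)$ has constant term $1$ and degree $\deg h$. Take a neighborhood $U'$ of $G_ah$ as in Lemma~\ref{lem:cont}, given by conditions at the places in a finite set $S'\supseteq S$. By weak approximation choose $h_s'\in k[X]_{\leq\deg h_s}$ and $h'\in k[X]_{\leq\deg h}$ such that
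\begin{itemize}
\item at the places in $S$, $h_s'$ is close to $F_s(a,X)$ and $h'$ is close to $h$;
\item at the places in $S'\setminus S$, $h_s'$ is close to $h_s(a^{-s}X)$ and $h'$ is close to $G_a$.
\end{itemize}
Then $h'\prod_sh_s'(a^sX)$ is close to $G_ah$ at every place in $S'$. So we can arrange that it lies in $U'$, and also that $h_s'\in U_s$ and $h'\in U$. Using~\eqref{eq:scale}, with probability $>1-(m+2)\eta$ we get
\[
[G_a]+[h]=[h']+\sum_s[h_s'(a^sX)]=[h]+\sum_s[h_s(a^sX)].\qedhere
\]
\end{proof}

\subsection{Only the values at $0$ and $\infty$ matter}

\begin{prop}\label{prop:ends}
If $c\in k(X)$ and $c(0),c(\infty)\in(k^\times)^\ell$, then $[c]=0$ almost surely.
\end{prop}
\begin{proof}
After multiplying $c$ by the $\ell$th power of a suitable $(\alpha+\beta X)/(1+X)$, we have $c(0)=c(\infty)=1$. Write $c=f/g$, where $f,g\in k[X]$ have constant term $1$, the same degree $d$, and the same leading coefficient. Suppose $[c]\neq0$ with probability $\varepsilon>0$.

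Fix $n$. For $\sigma\subseteq\{1,\dots,n\}$ and $0\leq i\leq n$ consider
\[
G:=\prod_{j\in\sigma}f(Z^{2j}X)+Z^{2i+1}X\prod_{j\in\sigma}g(Z^{2j}X).
\]
For $1\leq s\leq2n+1$, put $(f_s,g_s):=(f,g)$ if $s=2j$ with $j\in\sigma$, and $(f_s,g_s):=(1,1)$ otherwise. Substitute $Z^{-s}X$ for $X$ in $G$. For $2j<s$ the $j$th factors of the two products have the same dominant monomial, and for $2j>s$ both are $1+O(Z)$. So up to a monomial factor we obtain
\[
f_s(X)\big(1+O(Z)\big)+Z^{2i+1-s}Xg_s(X)\big(1+O(Z)\big).
\]
Hence the roots of $G$ of $Z$-adic valuation $-s$, multiplied by $Z^s$, reduce to the roots of
\[
h_s:=\begin{cases}f_s&\text{if }s<2i+1,\\ 1+X&\text{if }s=2i+1,\\ g_s&\text{if }s>2i+1,\end{cases}
\]
counted with multiplicity. The degrees of the $h_s$ add up to $d|\sigma|+1=\deg_XG$. As $G(Z,0)=1$, grouping the roots by valuation gives a factorization as in Lemma~\ref{lem:split}.

For $a\in H$ put $c_j:=c(a^{2j}X)$, $x_\sigma:=\prod_{j\in\sigma}c_j$ and $b_i:=a^{2i+1}X$. Then $x_\sigma+b_i=G(a,X)/\prod_{j\in\sigma}g(a^{2j}X)$. By Lemma~\ref{lem:split} we can fix $a$ such that, with probability $>1-\varepsilon/2$,
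\[
[x_\sigma+b_i]=[1+b_i]+\sum_{j\in\sigma,\ j\leq i}[c_j]\qquad\text{for all $\sigma$ and $i$.}
\]
The set $I_t:=\{j\in\{1,\dots,n\}:[c_j]_t\neq0\}$ has expected size $\varepsilon n$. So it has size at least $\varepsilon n/2$ with probability at least $\varepsilon/2$. Take $t$ for which both events occur. Then for all $\sigma$ and all $i\in I_t$,
\[
\left[\frac{(x_\sigma+b_i)(1+b_{i-1})}{(x_\sigma+b_{i-1})(1+b_i)}\right]_t=0\quad\Longleftrightarrow\quad i\notin\sigma.
\]
Identifying $R_t$ with $L^e$, the left side is one fixed formula evaluated at $x_\sigma(\theta_t)$ and at the parameters $b_i(\theta_t)$, $b_{i-1}(\theta_t)$, $t$. For large $n$ this contradicts NIP.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flag}}
We first show, for every invariant measure, that
\begin{equation}\label{eq:albert}
\chi(1+t)\text{ is a multiple of }\chi(t)\text{, almost surely.}
\end{equation}
Since $t\mapsto-t$ takes invariant measures to invariant measures and $-1\in P$, we may prove this with $1-t$ in place of $1+t$. Proposition~\ref{prop:ends} with $e=\ell$ shows that almost surely all the elements $1-\zeta^i\theta_t$ have the same class in $R_t$. If $t\in P$, then $R_t$ is a product of copies of $L$, and $1-t=\prod_{i<\ell}(1-\zeta^i\theta_t)$ lies in $P$.

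If $t\notin P$, we use a classical computation from Kummer theory. Now $R_t$ is a cyclic extension of $L$, with generator $\tau\colon\theta_t\mapsto\zeta\theta_t$. For $u:=1-\theta_t$ we have $\tau u/u=s^\ell$ with $s\in R_t^\times$. The norm of $s$ is $\zeta^j$ for some $j$, and this is also the norm of $\omega^j$. By Hilbert's Theorem~90, $s=\omega^j\tau y/y$ for some $y\in R_t^\times$. Hence $u/(\theta_t^jy^\ell)$ is fixed by $\tau$, so it lies in $L$. Taking norms gives $1-t\in t^jP$. This proves~\eqref{eq:albert}.

\medskip\noindent
Suppose (1) fails. By~\eqref{eq:albert} there is $j\in\{2,\dots,\ell-1\}$ such that, with positive probability, $\chi(t)\neq0$ and $\chi(1+t)=j\chi(t)$. Choose $r\geq1$ with $rj\equiv-1\bmod\ell$. Apply Proposition~\ref{prop:ends}, with $e=1$, to the countably many functions
\[
\frac{1+bX(1+X)^r}{(1+X)^{r+1}}\qquad\big(b\in(\Q^\times)^\ell\big).
\]
We find $t$ as above such that $w:=t(1+t)^r$ satisfies, for all $b\in(\Q^\times)^\ell$,
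\[
\chi(bw)=0,\qquad\chi(1+bw)=(r+1)j\,\chi(t)=(j-1)\chi(t)\neq0.
\]
Push an invariant mean on the abelian group $(\Q^\times)^\ell$ forward along $b\mapsto bw$. The result is an invariant measure violating~\eqref{eq:albert}. This proves (1).

\medskip\noindent
For (2), let $\gamma\in\Q^\times\cap P$. The image of an invariant measure under $t\mapsto\gamma t^\ell$ is invariant and concentrated on $P$. So $\chi(1+\gamma t^\ell)=0$ almost surely, by~\eqref{eq:albert}. Now apply Proposition~\ref{prop:ends}, with $e=1$, to $(1+\gamma X^\ell)/\big((1+\gamma X)(1+X)^{\ell-1}\big)$. \qed

\section{Constructing a Valuation}\label{sec:val}

\noindent
We keep the assumptions of Section~\ref{sec:scale} and prove:

\begin{theorem}\label{thm:val}
If $P\neq L^\times$, then $L$ has a non-trivial valuation of residue characteristic zero whose maximal ideal $\mm$ satisfies $1+\mm\subseteq P$.
\end{theorem}

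\noindent
The idea is to compare two elements by asking which of them determines the class of a random linear combination.

\subsection{Random scalars}
Let $\Sigma:=\Q^\times\cap P$. The affine group of $\Q$ is solvable, so $\Q$ has a mean $m_0$ invariant under this group. By Corollary~\ref{cor:Sigma}, $m_0(\Sigma)>0$. A subset of $\Q$ which is bounded at some place has infinitely many disjoint translates, and so is $m_0$-null. As $\Sigma$ is open, for each $q\in\Q$ we get $(\rho+q)/\rho\in\Sigma$ for $m_0$-almost all $\rho$. Therefore
\[
m(Y):=m_0(Y\cap\Sigma)/m_0(\Sigma)
\]
is a mean on $\Q$ which is concentrated on $\Sigma$ and is invariant under multiplication by $\Sigma$ and under translation by $\Q$.

From now on, probabilities involving $\rho_1,\dots,\rho_n$ are computed by iterated integration against $m$, with $\rho_n$ innermost and $\rho_1$ outermost. We only ever intersect finitely many events. The following rules are immediate.
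\begin{enumerate}
\item[(R1)] A subsequence of length $n'$ has the same law as $(\rho_1,\dots,\rho_{n'})$. Events concerning different single coordinates are independent.
\item[(R2)] The tuple $(\rho_1,\rho_2/\rho_1,\dots,\rho_n/\rho_{n-1})$ has the same law as $(\rho_1,\dots,\rho_n)$.
\item[(R3)] The law does not change if a coordinate is multiplied by an element of $\Sigma$, or if $\rho_j$ is replaced by $\rho_j+\rho_i$ with $i<j$.
\end{enumerate}

\begin{lemma}\label{lem:sums}
Let $a_1,\dots,a_n\in L^\times$, and put $s_I:=\sum_{i\in I}\rho_ia_i$. If $I,J\subseteq\{1,\dots,n\}$ are disjoint and non-empty, then almost surely $s_I$, $s_J$, $s_{I\cup J}$ are non-zero and
\[
\chi(s_{I\cup J})\in\{\chi(s_I),\chi(s_J)\}.
\]
\end{lemma}
\begin{proof}
Each sum vanishes for at most one value of its innermost variable. Multiplying all $\rho_j$ with $j\in J$ by the same element of $\Sigma$ shows that the law of $s_J/s_I$ is an invariant measure. Apply Theorem~\ref{thm:flag}(1).
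\end{proof}

\subsection{The order}
For $a,b\in L^\times$ write $a\to b$ if $\chi(a)\neq\chi(b)$ and, with positive probability, $\chi(\rho_1a+\rho_2b)=\chi(b)$. The latter event depends only on $\rho_2/\rho_1$. The relation $\to$ is preserved when both sides are multiplied by the same element of $L^\times$, and when one side is multiplied by an element of $\Sigma$.

\begin{lemma}\label{lem:arrow}
\mbox{}
\begin{enumerate}
\item If $\chi(a)\neq\chi(b)$ and $b\not\to a$, then $\rho_1b+\rho_2a$ and $\rho_1a+\rho_2b$ almost surely have class $\chi(b)$. In particular $a\to b$.
\item If $a_1\to a_2\to\dots\to a_n$ and $\chi(a_1)\neq\chi(a_n)$, then $a_1\to a_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the claim about $\rho_1b+\rho_2a$ follows from Lemma~\ref{lem:sums}. By the same lemma, $(\rho_1b+\rho_2a)+\rho_3b$ almost surely has class $\chi(b)$. By (R3) and (R1), this sum has the same law as $\rho_1a+\rho_2b$.

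For (2), first let $n\in\{3,4\}$ and suppose $a_1\not\to a_n$. Put $z_i:=\rho_ia_i$ and $\chi_i:=\chi(a_i)$. By (R1) and (R2), with positive probability $\chi(z_i+z_{i+1})=\chi_{i+1}$ for all $i<n$. Almost surely $\chi(z_1+z_n)=\chi_1$. Now apply Lemma~\ref{lem:sums} to the total sum in several ways. If $n=3$, the three ways of splitting off one term put its class in
\[
\{\chi_2,\chi_3\}\cap\{\chi_3,\chi_1\}\cap\{\chi_1,\chi_2\}=\emptyset.
\]
If $n=4$, the groupings $(z_1+z_2)+(z_3+z_4)$ and $(z_2+z_3)+(z_1+z_4)$ put its class in $\{\chi_2,\chi_4\}\cap\{\chi_3,\chi_1\}=\emptyset$. Both cases are absurd. For $n\geq5$, one of $a_3$, $a_4$ has class different from $\chi(a_1)$. So the chain can be shortened, and we use induction.
\end{proof}

\noindent
Write $a\preccurlyeq b$ if there is a chain $a=a_1\to\dots\to a_n=b$ with $n\geq1$. Write $a\prec b$ if $a\preccurlyeq b$ and $b\not\preccurlyeq a$. By Lemma~\ref{lem:arrow}, any two elements of different classes are comparable under $\preccurlyeq$, and on such pairs $\preccurlyeq$ agrees with $\to$.

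\begin{lemma}\label{lem:v}
There are an ordered abelian group $\Gamma$ and a surjective group morphism $v\colon L^\times\to\Gamma$ such that $a\prec b$ if and only if $v(a)>v(b)$.
\end{lemma}
\begin{proof}
The relation $\prec$ is a strict partial order, invariant under multiplication. It suffices to show that if $a\prec b$ and $c\in L^\times$, then $a\prec c$ or $c\prec b$. A chain from $a$ to $b$ contains a step $x\to y$ with $x\prec y$, and $\chi(c)$ differs from $\chi(x)$ or from $\chi(y)$. In the first case $x\prec c$ or $c\preccurlyeq x$. In the second case $y\preccurlyeq c$ or $c\prec y$. Each alternative gives $a\prec c$ or $c\prec b$.
\end{proof}

\noindent
For elements of different classes we now have $a\to b$ if and only if $v(a)\geq v(b)$. Say that $b$ \emph{absorbs} $a$ if $v(b)<v(a)$ or $\chi(b)=\chi(a)$. In that case Lemmas~\ref{lem:sums} and~\ref{lem:arrow}(1) show that $\rho_ia+\rho_jb$ almost surely has class $\chi(b)$, for any $i\neq j$.

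\subsection{Proof of Theorem~\ref{thm:val}}
We check that $v$ has the required properties.

\medskip\noindent
\emph{The ultrametric inequality.} Suppose $a$, $b$ and $u:=a+b$ are non-zero and $v(u)<\min\{v(a),v(b)\}$. By (R3), for every $c\in L$ the sums
\begin{equation}\label{eq:twosums}
\rho_1c+\rho_2a+\rho_3b\qquad\text{and}\qquad\rho_1c+\rho_2u+\rho_3b
\end{equation}
have the same law.

Assume first that there is $c\in L^\times$ with $\chi(c)\neq\chi(u)$ and $v(u)\leq v(c)<\min\{v(a),v(b)\}$. By (R3) and (R1), the sums in~\eqref{eq:twosums} have the same laws as
\[
(\rho_1c+\rho_3a)+(\rho_2c+\rho_4b)\qquad\text{and}\qquad(\rho_1c+\rho_2u)+(\rho_3u+\rho_4b),
\]
respectively. The first almost surely has class $\chi(c)$, because $c$ absorbs $a$ and $b$. The second has class $\chi(u)$ with positive probability, because $c\to u$ and $u$ absorbs $b$. This is a contradiction.

So there is no such $c$. In particular $\chi$ vanishes on $\ker v$, and so factors through~$v$. Let $a'\in\{a,b\}$ have the least value. Then $a'$ absorbs the other element, and $u$ absorbs $b$. Taking $c=0$ in~\eqref{eq:twosums} gives $\chi(a')=\chi(u)$. Thus $\chi$ is constant on $\{c:v(u)\leq v(c)\leq v(a')\}$. But $a'\prec u$, so this set contains a chain from $a'$ to $u$ with at least one step, and consecutive terms of a chain have different classes. This contradiction shows that $v$ is a valuation.

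\medskip\noindent
\emph{The inclusion $1+\mm\subseteq P$.} Let $x\in L^\times$ with $v(x)>0$. Both $1$ and $1+x$ absorb $x$, and $\rho_1+\rho_2x$ has the same law as $\rho_1(1+x)+\rho_2x$. Hence $\chi(1+x)=0$.

\medskip\noindent
\emph{The residue characteristic.} Let $\gamma\in\Sigma$. Given a chain from $\gamma$ to $1$ with at least one step, multiply its first term by $\gamma^{-1}$ and its last term by $\gamma$. This gives a chain from $1$ to $\gamma$. So $\gamma\not\prec1$, and likewise $\gamma^{-1}\not\prec1$. Thus $v$ vanishes on $\Sigma$, and hence on $\Q^\times$.

\medskip\noindent
\emph{Non-triviality.} Take $c\in L^\times\setminus P$. Replacing $c$ by $c^{-1}$ if necessary, we have $1\to c$. The law of $t:=1/(\rho_1c)$ is an invariant measure under which $t\notin P$ almost surely and $1+t\in P$ with positive probability. By Theorem~\ref{thm:flag}(2) and saturation, there is $t_0\in L^\times\setminus P$ with $1+\gamma t_0\in P$ for all $\gamma\in\Sigma$. Then $1\not\to t_0$, so $v(t_0)>0$. \qed

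\section{Henselianity}\label{sec:hens}

\subsection{Canonical $\ell$-henselian valuations}
\emph{In this subsection $L$ is a field of characteristic zero containing $\sqrt{-1}$ and the $\ell^2$th roots of unity.} A valuation on $L$ is \emph{$\ell$-henselian} if it extends uniquely to every Galois extension of $\ell$-power degree. A field is \emph{$\ell$-closed} if it has no Galois extension of degree $\ell$.

\begin{fact}[\cite{Koe95,JK}]\label{fac:lhens}
\mbox{}
\begin{enumerate}
\item A valuation on $L$ is $\ell$-henselian if and only if it extends uniquely to every Galois extension of degree $\ell$. This is an elementary property of the valued field.
\item Two $\ell$-henselian valuations on $L$ whose residue fields are not $\ell$-closed are comparable.
\item There is a canonical $\ell$-henselian valuation $v_L$ on $L$, whose residue field either is $\ell$-closed or has no non-trivial $\ell$-henselian valuation.
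\item One parameter-free formula defines $v_{L'}$ in every field $L'\equiv L$.
\end{enumerate}
\end{fact}

\noindent
By (1) and Kummer theory, $v$ is $\ell$-henselian if and only if every element of $L^\times$ which is an $\ell$th power in the henselization lies in $P(L)$. In residue characteristic zero this just says $1+\mm\subseteq P(L)$. It also follows that
\begin{equation}\label{eq:restrict}
\parbox{0.82\textwidth}{if $L\subseteq L'$ and $P(L')\cap L=P(L)$, then every $\ell$-henselian valuation on $L'$ restricts to an $\ell$-henselian valuation on $L$.}
\end{equation}

\begin{lemma}\label{lem:residue}
If $L$ has SEH, then $Lv_L$ is finite, or is $\ell$-closed of characteristic zero.
\end{lemma}
\begin{proof}
By Fact~\ref{fac:lhens}(4) we may assume that $L$ is $\aleph_1$-saturated. Then $Lv_L$ is $\aleph_1$-saturated and has SEH. Suppose it is infinite. It has characteristic zero by Fact~\ref{fac:CS}, and so contains a primitive $\ell^2$th root of unity. If it were not $\ell$-closed, Theorem~\ref{thm:val} would give it a non-trivial $\ell$-henselian valuation, contrary to Fact~\ref{fac:lhens}(3).
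\end{proof}

\subsection{Descent from a Sylow extension}
The next lemma is a form of a result of Koenigsmann~\cite{Koe03}; see also \cite[Section~4.4]{EP}. We include a proof. It uses F.~K.~Schmidt's theorem that a field with two independent non-trivial henselian valuations is separably closed.

\begin{lemma}\label{lem:descent}
Let $K'$ be a finite extension of a field $K$ of characteristic zero, with $\sqrt{-1}\in K'$, and let $M$ be the fixed field of a Sylow $\ell$-subgroup of $G_{K'}$. Let $w$ be a henselian valuation on $M$, no proper coarsening of which has separably closed residue field. Then $w|_K$ is henselian.
\end{lemma}
\begin{proof}
Let $\overline w$ be the extension of $w$ to the algebraic closure, and let $\Delta\subseteq G_K$ be its stabilizer. We must show $\Delta=G_K$. Let $N\subseteq G_{K'}$ be an open normal subgroup of $G_K$. Then $G_M\cap N$ is a Sylow subgroup of $N$. By the Frattini argument $G_K=NT$, where $T$ is the normalizer of $G_M\cap N$ in $G_K$.

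The fixed field $M'$ of $G_M\cap N$ is finite over $M$. No proper coarsening of $w':=\overline w|_{M'}$ has separably closed residue field. This follows from the Artin--Schreier theorem, since no residue field of $M$ is real closed. Let $\tau\in T$, so $\tau M'=M'$. If $\tau w'\neq w'$, then these two henselian valuations are incomparable, as they extend the same valuation on $K$. Their finest common coarsening is then a proper coarsening of $w'$, and has separably closed residue field by Schmidt's theorem. This is impossible, so $T\subseteq\Delta$. Thus $G_K=N\Delta$ for all such $N$. Since $\Delta$ is closed, $\Delta=G_K$.
\end{proof}

\subsection{Proof of the Main Theorem}
It remains to prove (1)~$\Rightarrow$~(3). Let $K$ be an infinite field with SEH, so $\operatorname{char}K=0$. For each prime $\ell$ we make the following construction.

Let $K_\ell$ be obtained from $K$ by adjoining $\sqrt{-1}$ and the $\ell^2$th roots of unity. Let $M_\ell$ be the fixed field of a Sylow $\ell$-subgroup of $G_{K_\ell}$, and let $\mathcal F$ be the directed set of finite extensions of $K_\ell$ inside $M_\ell$. All $L\in\mathcal F$ have SEH. They have degree prime to $\ell$ over $K_\ell$, so $P(L')\cap L=P(L)$ whenever $L\subseteq L'$ are in $\mathcal F$.

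Fix an ultrafilter on $\mathcal F$ containing the set $\{L':L'\supseteq L\}$ for each $L\in\mathcal F$. The field $M_\ell$ embeds in the ultraproduct of the valued fields $(L,v_L)$. Let $w_\ell$ be the induced valuation on $M_\ell$. An element of $M_\ell$ which is an $\ell$th power in the ultraproduct is one in $M_\ell$. So $w_\ell$ is $\ell$-henselian by Fact~\ref{fac:lhens}(1) and~\eqref{eq:restrict}. As $G_{M_\ell}$ is a pro-$\ell$ group, $w_\ell$ is henselian. By Lemma~\ref{lem:residue} we are in one of two cases.

\medskip\noindent
\textbf{Case 1:} \emph{For some $\ell$, the field $Lv_L$ is finite for almost all $L\in\mathcal F$.} Fix such an $L$, with $|Lv_L|=q$. For almost all $L'$, the restriction of $v_{L'}$ to $L$ is $\ell$-henselian by~\eqref{eq:restrict} and has finite residue field. It is comparable with $v_L$ by Fact~\ref{fac:lhens}(2). Finite fields have no non-trivial valuations, so it equals $v_L$. Thus $w_\ell|_L=v_L$.

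The residue field of $w_\ell$ is not separably closed. Otherwise, by Hensel's lemma, $M_\ell$ would contain a primitive $(q^\ell-1)$th root of unity. This root would generate a Galois extension of $L$ of degree prime to $\ell$ whose residue degree is divisible by $\ell$, which is impossible. It follows that no coarsening of $w_\ell$ has separably closed residue field either.

By Lemma~\ref{lem:descent}, $v:=w_\ell|_K$ is henselian, and its residue field is finite. Its extension $v_L$ is henselian and definable in the NIP field $L$. By Fact~\ref{fac:AKE}(2), $v_L$ is finitely ramified, and hence so is $v$.

\medskip\noindent
\textbf{Case 2:} \emph{For every $\ell$, the field $Lv_L$ is $\ell$-closed of characteristic zero for almost all $L\in\mathcal F$.} Then the residue field of $w_\ell$ has characteristic zero, all its elements are $\ell$th powers, and its absolute Galois group is pro-$\ell$. So it is algebraically closed. Replace $w_\ell$ by its coarsest coarsening with separably closed residue field \cite[Theorem~4.4.2]{EP}. By Lemma~\ref{lem:descent}, $v_\ell:=w_\ell|_K$ is henselian. It has residue characteristic zero, and $G_{M_\ell}$ has trivial image under the natural surjection $G_K\to G_{Kv_\ell}$.

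If some $Kv_\ell$ is algebraically closed, we are done. Otherwise the $v_\ell$ are pairwise comparable, by Schmidt's theorem. The intersection of their valuation rings is then the ring of a valuation $v$ whose maximal ideal is the union of their maximal ideals. So $v$ is henselian, of residue characteristic zero. For each $\ell$ the surjection $G_K\to G_{Kv}$ factors through $G_{Kv_\ell}$, and therefore kills $G_{M_\ell}$, a Sylow $\ell$-subgroup of an open subgroup of $G_K$. Hence all Sylow subgroups of $G_{Kv}$ are finite. By the Artin--Schreier theorem the absolute Galois group of $Kv(\sqrt{-1})$ is torsion-free, so it is trivial. Thus $Kv$ is real closed or algebraically closed. \qed

\subsection{Valued fields}
We now deduce the corollary from the introduction. We follow the argument by which Halevi, Hasson and Jahnke~\cite{HHJ} derive the henselianity conjecture from Shelah's conjecture. Their main theorem says that a t-henselian NIP field, possibly with extra structure, has at most one definable V-topology. Real closed fields and fields with a non-trivial henselian valuation are t-henselian.

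\begin{cor}\label{cor:valued}
For an infinite valued field $(K,\OO)$ the following are equivalent:
\begin{enumerate}
\item $(K,\OO)$ has SEH;
\item $(K,\OO)$ has a distal expansion;
\item $(K,\OO)$ is henselian and finitely ramified, and its residue field has SEH.
\end{enumerate}
\end{cor}
\begin{proof}
The Main Theorem and Fact~\ref{fac:AKE}(1) give (3)~$\Rightarrow$~(2), and Fact~\ref{fac:CS} gives (2)~$\Rightarrow$~(1). Assume (1), and suppose $\OO$ is not henselian. Then $\OO$ has two incomparable extensions $\OO_1$, $\OO_2$ to some finite normal extension of $K$. Both are definable in $(K,\OO)$ \cite[Lemma~9.4.8]{JohnsonThesis}. They induce two independent non-trivial definable valuations on the residue field $F$ of $\OO_1\OO_2$. The field $F$ is infinite and has SEH. By the Main Theorem it is real closed or has a non-trivial henselian valuation; note that algebraically closed fields of characteristic zero have one. This contradicts the theorem of~\cite{HHJ}, so $\OO$ is henselian.

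The residue field of $\OO$ has SEH, so it is finite or of characteristic zero. Finite ramification now follows from Fact~\ref{fac:AKE}(2).
\end{proof}

\subsection{Stable fields and trace definability}

\begin{cor}
Every infinite stable field with SEH is algebraically closed.
\end{cor}
\begin{proof}
Let $K$ be such a field, and suppose it is not algebraically closed. It is not real closed, so $G_{K(\sqrt{-1})}$ is non-trivial and torsion-free. Hence $G_{M_\ell}$ is non-trivial for some $\ell$, in the notation above, and some $L\in\mathcal F$ is not $\ell$-closed. By Lemma~\ref{lem:residue} the definable valuation $v_L$ is non-trivial, contradicting stability.
\end{proof}

\noindent
For the field of~\cite{newstable} the failure of SEH can be located. That field contains $\overline{\Q}$ and an element $t$ such that the $t-c$ with $c\in\overline{\Q}$ lie in distinct square classes. So no $X-c$ with $c\in\Q$ is steady at $t$ for $\ell=2$. By the proof of Theorem~\ref{thm:steady}, one of the relations $a-b\in W_\sigma$ defined there fails the strong Erd\H{o}s--Hajnal property.

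\medskip\noindent
Unlike the proof of the Main Theorem, its hypothesis concerns only finite configurations, and SEH is preserved under Walsberg's trace definability \cite[Proposition~7.1]{Walsberg}. Hence:

\begin{cor}
Every infinite field trace definable in a distal structure, for instance in an o-minimal structure or in $\Q_p$, has a distal expansion and satisfies condition~\textup{(3)} of the Main Theorem.
\end{cor}

\noindent
Walsberg~\cite{Walsberg} expects that an infinite field trace definable in an o-minimal structure is real closed or algebraically closed. The corollary reduces this to the henselian fields in~(3), but does not settle it.

We end with a question. The sets $W_\sigma$ involve negated power conditions inside an existential quantifier, and we also used SEH for residue fields of definable valuations.

\begin{problem}
Does the Main Theorem remain true if (1) is assumed only for existentially definable relations?
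\end{problem}

\end{document}
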